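\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand\C{\mathbb C}
\newcommand\sF{\mathcal F}
\newcommand\sP{\mathcal P}
\newcommand\sS{\mathcal S}
\newcommand\sO{\mathcal O}
\newcommand\sH{\mathcal H}
\newcommand\Nil{\mathcal N}
\newcommand\fh{\mathfrak h}
\newcommand\fb{\mathfrak b}
\newcommand\fn{\mathfrak n}
\newcommand\ft{\mathfrak t}
\newcommand\Cl{\mathsf C}
\newcommand\Spin{\mathsf S}
\newcommand\Par{\mathrm{Par}}
\newcommand\LL{\mathrm{LL}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Dfin{D_{\mathrm{fin}}}
\DeclareMathOperator\Spec{Spec}
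\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ad{Ad}
\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi{\theenumi}

\title{Irreducible representations as perverse coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E57 (primary), 14F08, 22E50, 14B15 (secondary)}
\keywords{perverse coherent sheaves, local cohomology, categorical local Langlands correspondence}

\begin{document}

\begin{abstract}
We define a perverse coherent t-structure on the stack of Langlands parameters of a $p$-adic group, for complexes supported over finitely many semisimple parameters.
For the Iwahori block of any split group, and for all blocks of $\GL_n$, we show that the categorical Langlands functor is t-exact and sends irreducible representations to coherent IC sheaves.
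We also determine its image.
The proof rests on the exactness of local cohomology along a Lagrangian in the nilpotent cone.
\end{abstract}

\maketitle

\section{Introduction}

The categorical local Langlands correspondence attaches to a smooth representation $\pi$ of a $p$-adic group $G(F)$ a complex $\LL(\pi)$ on the stack $\Par_G$ of Langlands parameters.
Ben-Zvi, Chen, Helm and Nadler \cite{BCHN} constructed such a functor for the Iwahori block of a split group and for all of $\GL_n$.
It is fully faithful but not exact: the trivial representation of $\GL_2$ already lands in degree $-1$.
So one would like a t-structure, defined by the geometry of $\Par_G$, which recognizes the representations among all complexes, and a geometric description of the irreducible ones.
A form of this question is raised in \cite[\S1.3]{BCHN}, and Fargues and Scholze suggest that the t-structure should be ``perverse-coherent'' \cite[Remark~I.10.3]{FS}.

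The theory of perverse coherent sheaves \cite{AB} does not apply as it stands, since it produces IC sheaves only if adjacent orbits differ in dimension by at least two.
A point of $\Par_G$ is a pair $(\varphi,N)$ of a representation of the Weil group and a monodromy operator, and the orbits of $N$ violate this condition.

We therefore stratify $\Par_G$ by the conjugacy class of $\varphi$ alone, without assuming that Frobenius is semisimple, and remove the variable $N$ by Koszul duality.
The stratum of $\varphi$ is $V_\varphi/S_\varphi$, where $V_\varphi$ is the vector space of possible $N$ and $S_\varphi$ is the centralizer of $\varphi$.
For every quasi-split $G$ we obtain a t-structure whose heart has finite length (Theorem~\ref{thm:IC}).
Its simple objects $\IC(\varphi,\sigma)$ extend the vector bundles on the strata given by irreducible representations $\sigma$ of $S_\varphi$.
Our main theorem (Theorem~\ref{thm:main}) says the following about the functors of \cite{BCHN}.
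\begin{itemize}
\item $\LL$ identifies the representations of finite length with a Serre subcategory of the perverse coherent sheaves. In particular, \emph{for every irreducible $\pi$ there is a pair $(\varphi,\sigma)$, unique up to conjugacy, with $\LL(\pi)\cong\IC(\varphi,\sigma)$.}
\item For $\GL_n$, the image consists of all perverse coherent sheaves whose torus weights lie in an explicit polytope $\Sigma$.
\item For an Iwahori block, $\IC(\varphi,\sigma)$ with $\varphi$ unramified is in the image if and only if its weights lie in $\Sigma$ and include a vertex of $\Sigma$.
\end{itemize}
The first statement holds for any block of any quasi-split group on which $\LL$ is given by a coherent Springer sheaf in the sense of Definition~\ref{def:springer}.
It implies a bound on Frobenius eigenvalues in terms of cohomological degree (Corollary~\ref{cor:weights}).

\begin{Ex}\label{ex:PGL2}
Let $G=\mathrm{PGL}_2$.
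Near the parameter of the trivial representation, $\Par_G$ is the quotient of $\{xN=0\}\subset\mathbb A^2$ by $\mathbb G_m$, where $x$ is a coordinate on Frobenius.
The only stratum over this parameter is given by the line $V=\{x=0\}$.
The Steinberg and the trivial representation correspond to $\sO_V$ and $V^*\otimes\sO_V[1]$.
Both are simple perverse sheaves, because our t-structure trades a twist by $V^*$ for a shift.
The polytope $\Sigma$ is a segment, and the weights of the two sheaves are its endpoints.
\end{Ex}

The proof starts from Koppensteiner's theorem \cite{Kop} that local cohomology along a \emph{measuring subvariety} is exact on perverse coherent sheaves.
We check that the nilradical of a Borel subalgebra is a measuring subvariety of the nilpotent cone, a point left open there.
The bound on weights is then the vanishing of some weight spaces of this exact functor, so it defines a Serre subcategory.
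On that subcategory, the weight spaces at the vertices of $\Sigma$ compute the right adjoint of $\LL$.
For example, they recover the Iwahori-fixed vectors of $\pi$ from $\LL(\pi)$.

Over a semisimple parameter which admits no monodromy, our t-structure is, up to shifts, that of Bezrukavnikov on a nilpotent cone \cite{Bez}.
Its role there was predicted by Hansen \cite[Conjecture~2.5.3]{Han}; see \cite{Cas} for recent work on this case.
At the parameter of the Steinberg representation of $\GL_n$, Hellmann \cite{Hel} describes the complexes $\LL(\pi)$ as shifted line bundles.
We do not know of an earlier description of $\LL(\pi)$ for all irreducible $\pi$.
The device of defining a t-structure by restricting to a zero section and regrading is due to Cautis and Williams \cite{CW}, who use it for Coulomb branches and point out its relation to Clifford algebras.
Polytopes of weights like ours appear in \cite{SV,HLS}.
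Langlands functors on further blocks are studied in \cite{Zhu,HSX}, and \cite{BMK} uses Koszul duality to relate coherent Springer sheaves to filtered $\mathcal D$-modules.

We do not treat blocks whose supercuspidal support has a non-supercuspidal parameter.
We also make no claim about the non-basic strata of $\mathrm{Bun}_G$.

\subsection{Setup and notation}

We work over $\C$.
Functors between derived categories are derived, and triangulated categories carry their dg enhancements.
We write $D^b_c(Y)^H$ for the bounded derived category of $H$-equivariant coherent sheaves on $Y$.
Support always means set-theoretic support.

Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$, Weil group $W_F$, inertia group $I_F$ and a fixed arithmetic Frobenius element $\Fr$.
Let $G$ be a quasi-split connected reductive group over $F$, with L-group ${}^LG=\hat G\rtimes\Gamma$, $\Gamma$ finite.
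Let $\Par^0_G$ be the smooth stack of L-homomorphisms $\varphi\colon W_F\to{}^LG$ which are trivial on an open subgroup of $I_F$, modulo $\hat G$.
Then $\Par_G$ is the derived zero locus of $\Ad\varphi(\Fr)-q$ in the vector bundle $\hat{\mathfrak g}^{\varphi(I_F)}$ over $\Par^0_G$.
The same definitions give $\Par^0_P$ and $\Par_P$ for a parabolic subgroup $P$.
We set
\[
S_\varphi=Z_{\hat G}(\varphi),\qquad V_\varphi=\{N\in\hat{\mathfrak g}^{\varphi(I_F)}:\Ad\varphi(\Fr)N=qN\}.
\]
The letter $\phi$ is reserved for semisimple parameters, which are the closed points of the coarse quotient of $\Par^0_G$.
Let $\Dfin(\Par_G)\subset D^b_c(\Par_G)$ consist of the complexes supported over finitely many such points.
It is the direct sum of the categories $D_\phi(\Par_G)$ of complexes supported over a single $\phi$.

\section{Measuring the nilpotent cone}
\label{sec:measuring}

Let $H$ be a reductive group, possibly disconnected, with maximal torus $T$ and Lie algebra $\fh=\fn^-\oplus\ft\oplus\fn$.
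Put $\fb=\ft\oplus\fn$ and $d=\dim\fn$, and let $\Nil\subset\fh$ be the nilpotent cone.
Base change to the completion of $\C[\fh]^H$ at the origin turns $\fh$, $\fb$ and $\ft$ into
\[
\fh^\wedge=\Spec R,\qquad \fb^\wedge=\Spec R_\fb,\qquad \ft^\wedge=\Spec\C[[\ft]].
\]
Let $D_\Nil\subset D^b_c(\fh^\wedge)^H$ be the subcategory of complexes supported on $\Nil$.
It is not affected by the completion.

We give $D_\Nil$ the perverse t-structure with perversity $p(O)=d-\frac12\dim O$.
The following facts are the results of \cite[\S\S3--4]{AB}, applied to the infinitesimal neighborhoods of $\Nil$.
The t-structure is bounded and its heart has finite length.
Each simple object is pushed forward from a perverse sheaf on $\Nil$, and its support is an orbit closure.
Let $O$ be an orbit with boundary $\partial O$.
There is an equivalence $j_{!*}$, inverse to restriction, from equivariant coherent sheaves on $\fh^\wedge\setminus\partial O$ supported on $O$ and placed in degree $p(O)$, to perverse sheaves supported on $\overline O$ without subobjects or quotients supported on $\partial O$.
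Tensoring with a finite-dimensional representation of $H$ is t-exact and commutes with $j_{!*}$.

Let $\Gamma_\fb$ be derived global sections with support in $\fb^\wedge$, and put
\[
\mathsf m(\sF)=\Gamma_\fb(\sF)\otimes\det(\fh/\fb)^*[d].
\]
This is a complex of $T$-modules.

\begin{Prop}\label{prop:exact}
The functor $\mathsf m$ is t-exact on $D_\Nil$.
\end{Prop}

We need the following geometric fact.

\begin{Lem}\label{lem:stci}
Let $Y\subseteq\Nil$ be the closure of an $H^\circ$-orbit of dimension $2m$.
Then $Y\cap\fn$ has dimension $m$, and in a neighborhood of itself in $Y$ it is the zero set of $m$ functions.
\end{Lem}

\begin{proof}
The dimension is given by \cite[Theorem~3.3.7]{CG}.
Grade $\C[Y]$ by a strictly dominant cocharacter, so that the functions of positive degree cut out $Y\cap\fb=Y\cap\fn$.
The ring $\C[Y\cap\fn^-]$ is positively graded of dimension $m$.
Lift a homogeneous system of parameters of it to homogeneous $f_1,\dots,f_m\in\C[Y]$.
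Their zero set $Z$ contains $Y\cap\fn$ and meets $\fn^-$ only in $0$.
It suffices to show that a component $Z'$ of $Z$ which meets $\fn$ is contained in $\fn$.

Such a component is $\mathbb G_m$-stable, so it contains $0$.
Let $Q=\C[Z']$ and let $\mathfrak m\subset Q_0$ be the ideal of $0$.
The zero set of $\mathfrak mQ$ consists of the points whose $\mathbb G_m$-orbit has $0$ in its closure.
It is thus $Z'\cap(\fn\cup\fn^-)$, which lies in $\fn$.
Hence the generators of positive degree are nilpotent in $Q/\mathfrak mQ$, and $Q_k=\mathfrak mQ_k$ for $k\gg0$.
As $Q_k$ is finite and torsion-free over $Q_0$, Nakayama's lemma gives $Q_k=0$ for $k\gg0$.
Since $Q$ is a domain, $Q_k=0$ for all $k>0$, that is, $Z'\subseteq\fn$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Lemma~\ref{lem:stci} says precisely that $\fn\subset\Nil$ is a measuring subvariety for the perversity $-\frac12\dim O$ in the sense of \cite{Kop}.
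It meets every orbit closure.
By the main theorem of \cite{Kop}, an object of $D^b_c(\Nil)^{H^\circ}$ is then perverse if and only if its local cohomology along $\fn$ is concentrated in degree $0$.
Our perversity is larger by $d$.
So $\mathsf m$ sends simple perverse sheaves to degree $0$, and the claim follows by d\'evissage.
\end{proof}

The origin is the only closed orbit in $\fh^\wedge$ and $H$ is reductive.
Hence every $\sF\in D^b_c(\fh^\wedge)^H$ has a \emph{minimal resolution}: it is represented by a bounded complex $E^\bullet\otimes R$, with $E^i$ finite-dimensional representations of $H$, whose differential vanishes at the origin.

\begin{Def}\label{def:window}
The \emph{weights of $\sF$} are the $T$-weights of $E^\bullet$, that is, of the cohomology of the derived fiber of $\sF$ at $0$.
Let $\Sigma\subset X^*(T)_{\mathbb R}$ be a convex lattice polytope stable under $N_H(T)$.
We say that $\sF$ lies \emph{in the window} if all its weights lie in $\Sigma$.
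\end{Def}

The window is closed under shifts, cones and direct summands.
The derived fiber is not t-exact, so the next statement is less obvious.

\begin{Prop}\label{prop:window}
Let $\mathcal W\subset D_\Nil$ consist of the objects in the window.
\begin{enumerate}
\item $\mathcal W$ is stable under perverse truncation, and its perverse objects are stable under subquotients.
\item Let $\chi$ be a vertex of $\Sigma$.
The weight space $(\sF|_{\ft^\wedge})_\chi$ of the derived restriction is a t-exact functor of $\sF\in\mathcal W$.
It is non-zero if and only if $\chi$ is a weight of $\sF$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\nu$ be a strictly dominant cocharacter.
The complex $\mathsf m(R)$ is concentrated in degree $0$, where it is the base change of $\Sym\fb^*\otimes\Sym(\fh/\fb)$.
Its $\nu$-weights are $\le0$.
Its part of $\nu$-weight $0$ is $\C[[\ft]]$, on which functions of $\nu$-weight $0$ act through their restriction to $\ft$.
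Now $\mathsf m(\sF)=E^\bullet\otimes\mathsf m(R)$.
So if all $\nu$-weights of $E^\bullet$ are $\le a$, then the same holds for $\mathsf m(\sF)$, and the parts of $\nu$-weight $a$ satisfy
\begin{equation}\label{eq:top}
\mathsf m(\sF)_a=E^\bullet_a\otimes\C[[\ft]]=(\sF|_{\ft^\wedge})_a.
\end{equation}
By minimality this complex is acyclic only if $E^\bullet_a=0$.
Thus $E^\bullet$ and $H^*\mathsf m(\sF)$ have the same largest $\nu$-weight.

Both $\Sigma$ and the set of weights of $\sF$ are stable under the Weyl group.
Hence $\sF\in\mathcal W$ if and only if, for every strictly dominant $\nu$, the $\nu$-weights of $H^*\mathsf m(\sF)$ are at most $\max_\Sigma\nu$.
By Proposition~\ref{prop:exact} this condition passes to truncations and subquotients.
This proves (i).

For (ii), choose a $\nu$ which kills no root and attains its maximum $a$ on $\Sigma$ only at $\chi$.
Take for $\fb$ the Borel subalgebra that makes $\nu$ dominant, and apply \eqref{eq:top} and Proposition~\ref{prop:exact}.
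\end{proof}

\section{Perverse coherent sheaves on the stack of parameters}
\label{sec:perverse}

Fix a semisimple parameter $\phi$ and put $H=S_\phi$ and $V=V_\phi$.
The group $H$ is reductive, and we use the notation of Section~\ref{sec:measuring} for it.
Let $X$ be the derived zero locus of
\[
\fh^\wedge\times V\to V,\qquad (x,v)\mapsto xv.
\]
Its dg ring of functions $A$ is freely generated over $A^0=R\otimes\Sym V^*$ by odd elements $\eta_\xi$ of degree $-1$, linear in $\xi\in V^*$, with $d\eta_\xi=\xi(xv)$.
The following local model is standard.

\begin{Lem}\label{lem:model}
The base change of $\Par^0_G$ to the completed local ring at $\phi$ of its coarse quotient is $\fh^\wedge/H$.
The base change of $\Par_G$ is $X/H$.
\end{Lem}

\begin{proof}
Send $h\in H$ to the parameter which agrees with $\phi$ on $I_F$ and takes $\Fr$ to $\phi(\Fr)h$.
As $\phi(\Fr)$ is semisimple, the resulting map from the adjoint quotient stack $H/H$ to $\Par^0_G$ is \'etale at $1$.
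It also identifies the stabilizers there.
By Luna's fundamental lemma \cite{Lun} it becomes an isomorphism over the completed local rings of the coarse quotients.
After this base change the functions on $H$ are the $H$-finite vectors in its completed local ring at $1$, and likewise for $\fh$ at $0$.
The exponential map identifies these two rings, which proves the first claim.

Write $\hat{\mathfrak g}^{\phi(I_F)}=V\oplus V'$, where $V'$ is the sum of the other eigenspaces of $\phi(\Fr)$.
On $V'$ the operator $\Ad(\phi(\Fr)e^x)-q$ is invertible at the origin, hence on all of $\fh^\wedge$.
On $V$ it is $x$ times the invertible operator $q(e^x-1)/x$.
This proves the second claim.
\end{proof}

The base change is flat and does not alter the infinitesimal neighborhoods of the fiber over $\phi$.
So $D_\phi(\Par_G)$ is the subcategory of $D^b_c(X)^H$ of complexes supported over $\Nil$.
Moreover, $\RHom$ in either direction between such a complex and any coherent complex can be computed on $X/H$.
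The parameters $\varphi$ with semisimplification $\phi$ correspond to orbits of points $x\in\Nil$, and then $S_\varphi=Z_H(x)$ and $V_\varphi=\ker(x|_V)$.

Some power $z=\phi(\Fr)^n$, $n>0$, lies in $\hat G$ and centralizes $\phi(I_F)$.
It is then a central element of $H$.
We say that an eigenvector of $z$ with eigenvalue $a$ has \emph{exponent} $\frac1n\log_q|a|$.
This grades every equivariant module by $\mathbb R$, and $R$, $V$, $V^*$ have exponents $0$, $1$, $-1$.
An element of cohomological degree $i$ and exponent $e$ has \emph{twisted degree} $i-\lfloor e\rfloor$.

Let $\Cl$ be the Clifford algebra over $R$ generated by $\psi_v$ and $\eta_\xi$, linear in $v\in V$ and $\xi\in V^*$, with the relations
\[
\psi_v^2=\eta_\xi^2=0,\qquad \psi_v\eta_\xi+\eta_\xi\psi_v=\xi(xv).
\]
As an equivariant $R$-module it is $R\otimes\bigwedge(V\oplus V^*)$.
Let $D^b_c(\Cl)^H$ be the bounded derived category of finitely generated equivariant $\Cl$-modules.

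\begin{Prop}\label{prop:koszul}
There is an equivalence $\kappa\colon D^b_c(X)^H\to D^b_c(\Cl)^H$.
The complex of $R$-modules underlying $\kappa\sF$ is $\sF\otimes^L_{A^0}R$, graded by twisted degree.
\end{Prop}

\begin{proof}
Make $\Cl$ a dg algebra with zero differential by giving $\psi_v$ degree $1$ and $\eta_\xi$ degree $-1$.
Both generators then have twisted degree $0$.
Regrade a dg $\Cl$-module by twisted degree, and multiply its differential by $(-1)^{\lfloor e\rfloor}$ in exponent $e$.
This identifies equivariant dg $\Cl$-modules with complexes of ordinary equivariant $\Cl$-modules.
We work with dg modules, and as usual only with those whose exponents are bounded above.

Let $v_i$ and $\xi_i$ be dual bases of $V$ and $V^*$.
Let $\mathsf K=\Sym V^*\otimes\Cl$, with differential the left multiplication by $\delta=\sum\xi_i\otimes\psi_{v_i}$.
We have $\delta^2=0$, and $\delta\eta_\xi+\eta_\xi\delta$ is the function $\xi(xv)\in A^0$.
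So $\mathsf K$ is a dg $(A,\Cl)$-bimodule, and we get adjoint functors
\[
\Psi=\mathsf K\otimes_\Cl-,\qquad \kappa=\Hom_A(\mathsf K,-).
\]
Let $\Cl_0=R\otimes\bigwedge V$ be the subalgebra generated by the $\psi_v$, and let $\mathsf K_0=\Sym V^*\otimes\Cl_0$.
Then $\mathsf K=A\otimes_{A^0}\mathsf K_0=\mathsf K_0\otimes_{\Cl_0}\Cl$.
Hence, on underlying modules over $A^0$ and $\Cl_0$, our adjunction is the one defined by $\mathsf K_0$:
\[
\Psi\sP=\Sym V^*\otimes\sP,\qquad \kappa\sF=\textstyle\bigwedge V^*\otimes\sF\simeq\sF\otimes^L_{A^0}R.
\]
This is the Koszul duality of \cite{BGG}.
Both functors preserve acyclic modules, and the unit and counit are quasi-isomorphisms.
Indeed, in each exponent only finitely many terms occur, and filtering by the exponents of the argument reduces the last claim to the exactness of the Koszul complex.
Finally, the two formulas show that both functors preserve finite generation of the total cohomology.
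\end{proof}

\begin{Def}\label{def:perverse}
A complex $\sF\in D_\phi(\Par_G)$ lies in ${}^pD^{\le0}$ (resp.\ ${}^pD^{\ge0}$) if the object of $D_\Nil$ underlying $\kappa\sF$ does.
The \emph{weights} of $\sF\in D^b_c(X)^H$ are those of $\kappa\sF$.
The \emph{window} is from now on taken with respect to the polytope
\[
\Sigma=\text{the convex hull of the weights of }\textstyle\bigwedge V^*.
\]
For complexes on $\Par_G$ we impose these conditions at every $\phi$.
\end{Def}

\begin{Thm}\label{thm:IC}
Definition~\ref{def:perverse} gives a bounded t-structure on $\Dfin(\Par_G)$ whose heart has finite length.
The simple objects $\IC(\varphi,\sigma)$ are indexed by the conjugacy classes of pairs of a point $\varphi$ of $\Par^0_G$ and an irreducible algebraic representation $\sigma$ of $S_\varphi$.

Let $\varphi$ correspond to the orbit $O\subset\Nil$ and let $\sigma$ have exponent $e$.
Then $\IC(\varphi,\sigma)$ is supported over $\overline O$.
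Away from $\partial O$ it is the vector bundle $\sigma\otimes\sO$ on the stratum $V_\varphi/S_\varphi$, placed in degree $p(O)+\lfloor e\rfloor$.
\end{Thm}

\begin{proof}
The functors $\kappa$ and $\Psi$ preserve the property of being supported over a given closed subset of $\fh^\wedge$.
So $D_\phi(\Par_G)$ is the category of modules over the monad $\Cl\otimes_R-$ on $D_\Nil$.
This monad is t-exact.
Hence the truncation functors lift to modules and define a bounded t-structure, whose heart consists of the $\Cl$-modules in the heart of $D_\Nil$.
In particular the heart has finite length.

Let $\sP$ be a simple module.
If $\sP_0$ is a non-zero subobject of the underlying perverse sheaf, then $\Cl\otimes_R\sP_0\to\sP$ is surjective.
If $\sP_1$ is a non-zero quotient, then $\sP\to\Hom_R(\Cl,\sP_1)$ is injective.
So $\sP_0$ and $\sP_1$ have the same support as $\sP$.
Taking $\sP_0$ simple, we see that this support is an orbit closure $\overline O$, and $\sP$ lies in the image of $j_{!*}$.
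The functor $j_{!*}$ is fully faithful and commutes with $\Cl\otimes_R-$.
It therefore matches the simple modules with support $\overline O$ and the simple equivariant sheaves of $\Cl$-modules on $O$.
The latter are the simple $Z_H(x)$-equivariant modules over the fiber $\Cl_x$, for $x\in O$.

The algebra $\Cl_x$ acts on $\bigwedge(xV)^*$, with $\eta_\xi$ acting by exterior multiplication and $\psi_v$ by contraction with $xv$.
The map to the endomorphism algebra is surjective.
Its kernel is generated by the radical of the quadratic form, so it is nilpotent.
Hence the simple equivariant modules are the $\sigma\otimes\bigwedge(xV)^*$ with $\sigma$ irreducible.
Applying $\Psi$ to such a module gives the Koszul resolution of $\sigma\otimes\sO_{\ker x}$.
Twisted degree $p(O)$ puts this sheaf in cohomological degree $p(O)+\lfloor e\rfloor$.
\end{proof}

We call the objects of the heart \emph{perverse coherent sheaves} on $\Par_G$.

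\section{Coherent Springer sheaves}
\label{sec:springer}

\begin{Def}\label{def:springer}
Let $M$ be a Levi subgroup of $G$ and put $T_M=Z(\hat M)^{\Gamma,\circ}$.
Let $\mathcal Z$ be a connected component of $\Par_M$ consisting of supercuspidal parameters, i.e.\ those with $Z_{\hat M}(\varphi)^\circ=T_M$.
Let $\mathcal E$ be a vector bundle on $\mathcal Z$ on which $T_M$ acts trivially.
The associated \emph{coherent Springer sheaf} $\sS\in D^b_c(\Par_G)$ is the sum, over the parabolic subgroups $P$ with Levi factor $M$, of the pull-push of $\mathcal E$ along
\[
\Par_M\leftarrow\Par_P\to\Par_G.
\]
\end{Def}

Repeated summands may be omitted without affecting anything below.

\begin{Prop}\label{prop:springer}
A coherent Springer sheaf $\sS$ lies in the window.
For $\sF\in\Dfin(\Par_G)$ in the window the following hold.
\begin{enumerate}
\item $\RHom(\sS,\sF)$ has finite-dimensional total cohomology and is t-exact in $\sF$.
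\item $\RHom(\sS,\sF)=0$ if and only if $\RHom(\sF,\sS)=0$.
\end{enumerate}
\end{Prop}

The proof takes place in the local model at a parameter $\phi$.
Put $L=Z_H(T)$.
Call a cocharacter $\nu$ of $T$ \emph{regular} if $Z_H(\nu)=L$ and $V^\nu=0$.
For such $\nu$, let $\fn\subset\fh$ and $U\subset V$ be the sums of the positive $\nu$-weight spaces, and let $B=L\exp\fn$.
The annihilator $U^\perp\subset V^*$ also has positive $\nu$-weights.
The character
\[
\chi_\nu=\det U^\perp
\]
of $B$ restricts on $T$ to the unique point of $\Sigma$ at which $\nu$ is maximal.
Likewise $\chi_{-\nu}=\det U^*$ gives the unique point at which $\nu$ is minimal.
Let $X_\nu$ be the derived zero locus of the action map $\fb^\wedge\times U\to U$.
For a representation $\tau$ of $L/T$, let $\sS_{\nu,\tau}$ be the push-forward of $\tau\otimes\sO$ along $X_\nu/B\to X/H$.

\begin{Lem}\label{lem:local}
The pull-back of $\sS$ to $X/H$ is a finite sum of complexes $\sS_{\nu,\tau}$ with $\nu$ regular.
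If $\sS_{\nu,\tau}$ occurs, then so does $\sS_{-\nu,\tau}$.
\end{Lem}

\begin{proof}
For a quotient stack $Y/K$, the stack of maps $\mathbb A^1/\mathbb G_m\to Y/K$ is a disjoint union over the conjugacy classes of cocharacters $\nu$ of $K$.
The piece indexed by $\nu$ is the attractor of $\nu$ in $Y$ modulo the attractor of $\nu$ in $K$ \cite[\S1.4]{HL}.
This mapping stack commutes with base change along the coarse quotient, because maps from $\mathbb A^1/\mathbb G_m$ to an affine scheme are constant.

Choose a cocharacter $\nu_P$ of $T_M$ defining $\hat P$.
Then $\Par_P^0$ is the piece indexed by $\nu_P$ of the mapping stack of $\Par^0_G$.
By Lemma~\ref{lem:model}, its base change is a union of pieces of the mapping stack of $\fh^\wedge/H$.
The pieces lying over $\mathcal Z$ are indexed by the finitely many classes of $\nu\in X_*(T)$ for which $(\phi,\nu)$ is $\hat G$-conjugate to some $(\phi',\nu_P)$ with $\phi'\in\mathcal Z$.

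After such a conjugation, $Z_H(\nu)=Z_{\hat M}(\phi)$ has the central identity component $T_M$.
So $T=T_M$ and $Z_H(\nu)=L$.
A power of $z$ lies in $T$.
It acts trivially on $V^\nu\subset\hat{\mathfrak m}$, but by a positive power of $q$ on $V$.
Hence $V^\nu=0$ and $\nu$ is regular.
The piece is thus $\fb^\wedge/B$, and $\mathcal E$ becomes a bundle $\tau\otimes\sO$ on $\ft^\wedge/L$.
As in Lemma~\ref{lem:model}, the equation for $N$ reduces to $xv=0$ on $V\cap\hat{\mathfrak p}=U$.
This gives $\sS_{\nu,\tau}$, and the opposite parabolic gives $\sS_{-\nu,\tau}$.
\end{proof}

Next we compute $\kappa\sS_{\nu,\tau}$.
Put $\Cl_\fb=\Cl\otimes_RR_\fb$.
Since $\fb$ preserves $U$, the $\psi_u$ with $u\in U$ and the $\eta_\xi$ with $\xi\in U^\perp$ generate an exterior algebra $\Lambda=R_\fb\otimes\bigwedge(U\oplus U^\perp)$ in $\Cl_\fb$, over which $\Cl_\fb$ is free on either side.
Letting these generators act by zero on $R_\fb$, we define the $B$-equivariant spinor module
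\[
\Spin_\nu=\Cl_\fb\otimes_\Lambda(R_\fb\otimes\chi_\nu),
\]
placed in twisted degree $0$.
Let $\mu\colon\fb^\wedge/B\to\fh^\wedge/H$ be the Grothendieck--Springer map.

\begin{Lem}\label{lem:spinor}
We have $\kappa\sS_{\nu,\tau}\cong\mu_*(\tau\otimes\Spin_\nu)$, and this object lies in the window.
Moreover, $\Spin_\nu\cong\Hom_\Lambda(\Cl_\fb,R_\fb\otimes\chi_{-\nu})$.
\end{Lem}

\begin{proof}
Write $V=U\oplus U'$ as a $T$-module, put $c=\dim U'$, and let $\omega$ be the generator of $\Spin_\nu$.
Then $\Spin_\nu$ is free over $R_\fb$ on the elements $\eta_I\psi_J\omega$, where $\eta_I$ and $\psi_J$ are monomials in bases of $U^*$ and of $U'$.
In particular, its fiber at $0$ has the same $T$-weights as $\bigwedge V^*$.

Let $\Spin'$ be the span of the basis elements with $|J|<c$.
It is stable under $B$, under all $\eta_\xi$, and under the $\psi_u$ with $u\in U$.
The quotient $\Spin_\nu/\Spin'$ is $R_\fb\otimes\bigwedge U^*$, generated by the $B$-invariant element $\psi_J\omega$ with $|J|=c$.
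We get an equivariant map of dg $A\otimes_RR_\fb$-modules
\[
\Psi\Spin_\nu=\Sym V^*\otimes\Spin_\nu\longrightarrow\Sym U^*\otimes\Spin_\nu/\Spin'=\sO(X_\nu).
\]
Filter both sides by $|I|$.
On the associated graded, the map is $R_\fb\otimes\bigwedge U^*$ tensored with the Koszul resolution of $\Sym U^*$ over $\Sym V^*$.
So it is a quasi-isomorphism.
The first claim follows, since $\tau$ has exponent $0$ and $\kappa$ commutes with $\mu_*$ by the projection formula.

The derived fiber of $\mu_*(\tau\otimes\Spin_\nu)$ at $0$ is the derived induction from $B$ to $H$ of $\tau\otimes\Spin_\nu\otimes^L_R\C$.
The weights of the latter complex have the form $\lambda+\beta$, where $\lambda\in\Sigma$ and $\beta$ is a weight of $\bigwedge(\fh/\fb)^*$.
Let $\rho$ be half the sum of the roots in $\fn$.
Then $\beta-\rho$ lies in the convex hull of the Weyl group orbit of $\rho$.
As $\Sigma$ is stable under $N_H(T)$, it is enough to consider induction from $B^\circ$ to $H^\circ$.
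By the Borel--Weil--Bott theorem, each irreducible constituent has a lowest weight $\lambda'$ with $\lambda'-\rho=w(\lambda+\beta-\rho)$ for some $w$ in the Weyl group.
For every dominant cocharacter $\nu'$ this gives
\[
\langle\lambda',\nu'\rangle=\langle w\lambda,\nu'\rangle+\langle w(\beta-\rho)+\rho,\nu'\rangle\ge\min\nolimits_\Sigma\nu'.
\]
All weights of the constituent then satisfy this inequality, and by Weyl invariance they lie in $\Sigma$.

For the last claim, filter $\Spin_\nu$ by $|I|+|J|$.
The generators of $\Lambda$ lower this filtration, and the top quotient is $R_\fb\otimes\det U^*$.
The projection to this quotient is therefore $\Lambda$-linear, and it induces a map $\Spin_\nu\to\Hom_\Lambda(\Cl_\fb,R_\fb\otimes\chi_{-\nu})$.
In the monomial bases this map is block triangular, and the diagonal blocks are the perfect pairings between complementary exterior powers of $U^*\oplus U'$.
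So it is an isomorphism.
\end{proof}

The following lemma is a spectral counterpart of Frobenius reciprocity and of Bernstein's second adjointness.

\begin{Lem}\label{lem:adjoint}
Let $\sF\in D^b_c(X)^H$ lie in the window. Then
\[
\RHom(\sS_{\nu,\tau},\sF)\cong\Hom_L\bigl(\tau\otimes\chi_\nu,\ \kappa\sF|_{\ft^\wedge}\bigr),
\]
and $\RHom(\sF,\sS_{-\nu,\tau})$ is the dual of this complex over $\C[[\ft]]$.
\end{Lem}

\begin{proof}
Put $\sP=\mu^*\kappa\sF$.
The map $\mu$ is proper, and its source and target have trivial canonical bundles and the same dimension.
So $\mu^*$ is both left and right adjoint to $\mu_*$.
The adjunctions are compatible with tensoring by vector bundles on $\fh^\wedge/H$, so they pass to $\Cl$-modules.
By Lemma~\ref{lem:spinor}, $\Spin_\nu$ is both induced and coinduced from $\Lambda$.
Hence
\begin{align*}
\RHom(\sS_{\nu,\tau},\sF)&=\RHom_{\Lambda,B}(R_\fb\otimes\tau\otimes\chi_\nu,\ \sP),\\
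\RHom(\sF,\sS_{\nu,\tau})&=\RHom_{\Lambda,B}(\sP,\ R_\fb\otimes\tau\otimes\chi_{-\nu}),
\end{align*}
where the right-hand sides are computed in $B$-equivariant $\Lambda$-modules.

In either case let $\mathcal Q$ be the non-equivariant $\RHom$ over $R_\fb$ of the same two arguments.
The weights of $\sF$ lie in $\Sigma$, on which $\nu$ is largest at $\chi_\nu$ and smallest at $\chi_{-\nu}$.
So the minimal resolution of $\kappa\sF$ represents $\mathcal Q$ by a bounded complex of free modules with generators of $\nu$-weight $\le0$.
The ring $R_\fb$ also has $\nu$-weights $\le0$, with $\C[[\ft]]$ in weight $0$.
Thus $\mathcal Q$ has $\nu$-weights $\le0$, and $\mathcal Q^L=(\mathcal Q|_{\ft^\wedge})^L$.

Now use the Koszul resolution of $\Lambda$ as a bimodule and the Chevalley--Eilenberg complex of $\fn$.
They give $\RHom_{\Lambda,B}$ a filtration, finite in each degree, with graded pieces
\[
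\bigl(\textstyle\bigwedge^i\fn^*\otimes\Sym^j(U\oplus U^\perp)^*\otimes\mathcal Q\bigr)^L[-i-j].
\]
The spaces $\fn^*$ and $(U\oplus U^\perp)^*$ have strictly negative $\nu$-weights, so only $i=j=0$ contributes.
Hence $\RHom_{\Lambda,B}=(\mathcal Q|_{\ft^\wedge})^L$.
In the first case this is the stated formula.
In the second case it is the dual of $\Hom_L(\tau\otimes\chi_{-\nu},\kappa\sF|_{\ft^\wedge})$, and we replace $\nu$ by $-\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:springer}]
The sheaf $\sS$ lies in the window by Lemmas~\ref{lem:local} and~\ref{lem:spinor}.
We may assume that $\sF\in D_\phi(\Par_G)$.
By Lemma~\ref{lem:adjoint}, $\RHom(\sS_{\nu,\tau},\sF)$ is a direct summand of $(\kappa\sF|_{\ft^\wedge})_{\chi_\nu}$.
This complex has finite-dimensional cohomology because $\ft\cap\Nil=\{0\}$, and it is t-exact in $\sF$ by Proposition~\ref{prop:window}.
This proves (i).
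Part (ii) follows from the duality in Lemma~\ref{lem:adjoint} and the symmetry in Lemma~\ref{lem:local}.
\end{proof}

\section{Representations}
\label{sec:reps}

Let $\mathfrak s$ be a Bernstein block of $G(F)$.
We say that a coherent Springer sheaf $\sS$ \emph{realizes} $\mathfrak s$ if $\sH=\RHom(\sS,\sS)$ is concentrated in degree $0$ and $\mathfrak s$ is identified with the category of right $\sH$-modules.
By results of Bernstein \cite{Ber}, $\sH$ is then finite over a finitely generated center and has finite global dimension.
So the representations of finite length are the finite-dimensional modules, and
\[
\LL=-\otimes^L_\sH\sS
\]
is a fully faithful functor from bounded complexes of finitely generated representations in $\mathfrak s$ to $D^b_c(\Par_G)$.

We use two results of \cite{BCHN}.
First, let $G$ be split.
Then the Iwahori block is realized by the sheaf attached to a maximal torus $M$, its unramified component $\mathcal Z$ and $\mathcal E=\sO$ \cite[Theorem~1.9]{BCHN}.
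Second, let $G=\GL_n$.
Then the blocks correspond bijectively to the connected components of $\Par_G$.
Each component is a product of unramified components for general linear groups, and the block is realized by the exterior product of the sheaves just described \cite[\S5]{BCHN}.
This product is the push-forward of $\sO$ from the stack of parameters with a flag whose subquotients run through fixed supercuspidal components.
So it is a coherent Springer sheaf.

\begin{Thm}\label{thm:main}
Let $\mathfrak s$ be a block realized by a coherent Springer sheaf.
\begin{enumerate}
\item $\LL$ is an equivalence from the category of finite length representations in $\mathfrak s$ to a Serre subcategory of the perverse coherent sheaves on $\Par_G$.
In particular, it sends each irreducible representation to some $\IC(\varphi,\sigma)$.
\item Let $\mathfrak s$ be the Iwahori block of a split group and let $\varphi$ be unramified.
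Then $\IC(\varphi,\sigma)$ is in the image if and only if its weights lie in $\Sigma$ and include a vertex of $\Sigma$.
\item The category of all finite length smooth representations of $\GL_n(F)$ is equivalent, via $\LL$, to the category of perverse coherent sheaves on $\Par_{\GL_n}$ which lie in the window.
\end{enumerate}
\end{Thm}

The last part needs one more lemma.

\begin{Lem}\label{lem:GL}
Let $G=\GL_n$ and let $\sF\in D_\phi(\Par_G)$ be a non-zero object in the window.
Then some weight of $\sF$ is a vertex of $\Sigma$.
\end{Lem}

\begin{proof}
Here $V$ is the space of representations, of a fixed dimension vector, of a union of equioriented quivers of type A, and $H$ is the corresponding product of general linear groups.
View $\sF$ as a complex on $\fh\times V$, with support $Y$.
Among the points in the projection of $Y$ to $V$, choose one, $N$, whose orbit has maximal dimension.
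We may assume that $N$ is in Jordan form, so that it divides the standard basis into chains.

We claim that $(0,N)\in Y$.
Some $(x,N)$ lies in $Y$, and $x$ is a nilpotent endomorphism of the quiver representation $N$.
The indecomposable representations have only scalar endomorphisms, and they can be ordered so that all maps between them go in one direction.
So conjugation by automorphisms of $N$ degenerates $x$ first to a tuple of nilpotent matrices and then to $0$.
This proves the claim.

Let $\nu$ be a cocharacter of $T$ which is constant on each chain and takes different values on different chains.
It fixes $N$.
Choose $\nu$-stable complements $\fh'$ to the stabilizer of $N$ in $\fh$, and $V'$ to $\fh N$ in $V$.
Then $W=\fh'\times(N+V')$ is a vector space with origin $(0,N)$, and it is isomorphic to $V$ as a representation of $\nu$.
The point $(0,N)$ is isolated in $Y\cap W$.
Indeed, $V$ has finitely many orbits.
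So for $(x,v)\in Y\cap W$ near this point, maximality puts $v$ in the orbit of $N$.
Then $v=N$ by transversality, and $xN=0$ forces $x=0$.

Let $\mathcal Q$ be the summand of the derived restriction $\sF|_W$ supported at $(0,N)$.
Its cohomology is non-zero and finite-dimensional.
Let $a\ge b$ be the largest and smallest $\nu$-weights in it.
The derived fiber of $\sF$ at $(0,N)$ is a Koszul complex $\mathcal Q\otimes\bigwedge V^*$.
Its part of weight $a+\max_\Sigma\nu$ is quasi-isomorphic, up to shift, to the Koszul complex of $\mathcal Q_a$ with respect to the coordinates of weight $0$.
This is non-zero by Nakayama's lemma.
In the same way the weight $b+\min_\Sigma\nu$ occurs.

The same fiber can be computed from a minimal free resolution of $\sF$ over $A^0$, and the weights of the generators of that resolution are the weights of $\sF$.
These lie in $\Sigma$, so $a\le0\le b$.
Hence $a=0$, and some weight of $\sF$ lies on the face of $\Sigma$ where $\nu$ is maximal.
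This face is a lattice translate of the parallelepiped spanned by the weights of $V^*$ killed by $\nu$.
Those weights are the differences $\epsilon_i-\epsilon_j$ for consecutive members $i,j$ of a chain, and they form part of a basis of $X^*(T)$.
So every lattice point of the face is a vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal W\subset\Dfin(\Par_G)$ consist of the objects in the window, and put $J=\RHom(\sS,-)$.
By Proposition~\ref{prop:window}, the t-structure restricts to $\mathcal W$, and the heart of $\mathcal W$ is a Serre subcategory of the perverse coherent sheaves.
Let $\mathcal D$ be the derived category of complexes of $\sH$-modules with finite-dimensional total cohomology.

An object $\pi\in\mathcal D$ is perfect, so $\LL(\pi)$ is built from $\sS$ by shifts, cones and summands.
It thus lies in the window.
The functions on $\Par^0_G$ act on $\LL(\pi)$ through the finite-dimensional algebra $\operatorname{End}(\pi)$, so $\LL(\pi)\in\Dfin(\Par_G)$.
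By Proposition~\ref{prop:springer}(i) we therefore have adjoint functors
\[
\LL\colon\mathcal D\rightleftarrows\mathcal W:\!J,
\]
where $J$ is t-exact and $J\circ\LL\cong\mathrm{id}$.

Let $\mathcal K\subset\mathcal W$ be the kernel of $J$.
By Proposition~\ref{prop:springer}(ii) there are no non-zero maps in either direction between $\LL(\mathcal D)$ and $\mathcal K$.
For $\sF\in\mathcal W$ the cone of $\LL(J\sF)\to\sF$ lies in $\mathcal K$, so this triangle splits.
Hence
\begin{equation}\label{eq:split}
\mathcal W=\LL(\mathcal D)\oplus\mathcal K.
\end{equation}

Let $\pi$ be a finite-dimensional module and put $\sF=\LL(\pi)$.
Since $J$ is t-exact, ${}^p\tau_{<0}\sF$ and ${}^p\tau_{>0}\sF$ lie in $\mathcal K$.
So the maps ${}^p\tau_{<0}\sF\to\sF$ and $\sF\to{}^p\tau_{>0}\sF$ vanish, which forces both truncations to be zero.
Thus $\sF$ is perverse.
A subobject or quotient of $\sF$ lies in $\mathcal W$.
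Its summand in $\mathcal K$ admits no non-zero map to or from $\sF$, and so it is zero.
The image of $\LL$ is therefore closed under subobjects and quotients.
It is closed under extensions because $\LL$ is fully faithful on $\mathcal D$.
This proves (i).

By \eqref{eq:split}, a simple perverse sheaf $\sF$ is in the image if and only if $\sF\in\mathcal W$ and $J\sF\neq0$.
In the situations of (ii) and (iii), let $\phi$ lie on the component belonging to $\mathfrak s$.
Then $L=T$ and $\tau$ is trivial.
Every sufficiently general cocharacter of $T$ defines a parabolic subgroup which contributes to $\sS$ in Lemma~\ref{lem:local}.
Hence $J\sF$ is a sum of complexes $(\kappa\sF|_{\ft^\wedge})_\chi$ over vertices $\chi$ of $\Sigma$, in which every vertex occurs up to the action of $N_H(T)$.
By Proposition~\ref{prop:window}(ii), $J\sF\neq0$ if and only if some vertex is a weight of $\sF$.
This proves (ii).
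For $\GL_n$, Lemma~\ref{lem:GL} now shows that $\mathcal K$ has no non-zero object on the component of $\mathfrak s$.
Summing over all blocks gives (iii).
\end{proof}

The next two examples concern the Iwahori block of a split group.

\begin{Ex}
Suppose that $H$ is connected, and let $E$ be irreducible with highest weight $\lambda$ and exponent $e$.
Then $\IC(\phi,E)$ is the vector bundle $E\otimes\sO_V$ in degree $d+\lfloor e\rfloor$.
Its weights are those of $E\otimes\bigwedge\fh^*$, and the extreme ones are the Weyl conjugates of $\lambda+2\rho$.
So this bundle comes from an irreducible representation if and only if $\lambda+2\rho$ is a vertex of $\Sigma$.
If $H=T$, this accounts for all irreducible representations over $\phi$, as in Example~\ref{ex:PGL2} and \cite{Hel}.
\end{Ex}

\begin{Ex}
Let $\pi$ be irreducible and generic, i.e.\ a quotient of the antispherical module.
That module goes to $\sO$ \cite[Theorem~1.9]{BCHN}, so $\sF=\LL(\pi)$ has $\sF^H\ne0$.
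All points of $\Sigma$ other than the origin have negative exponent.
Hence the part of $\kappa\sF$ of exponent $0$ is $R\otimes_{R^{H^\circ}}\sF^{H^\circ}$, and its support is all of $\Nil$.
By the proof of Theorem~\ref{thm:IC}, the fiber of this part on the regular orbit is $\sigma$, which therefore has an invariant vector.
So $\LL(\pi)=\IC(\varphi,\mathbf 1)$, where the unipotent part of $\varphi(\Fr)$ is regular in $H$.
\end{Ex}

Finally, a representation $E$ of ${}^LG$ defines a vector bundle on $\Par_G$ with the automorphism $\varphi(\Fr)$.
Tensoring with this bundle is the spectral form of a Hecke operator.
In the conjecture of \cite{FS}, the groups below compute isotypic parts of the cohomology of spaces of local shtukas.

\begin{Cor}\label{cor:weights}
Let $\pi$ and $\pi'$ be representations of finite length in a block realized by a coherent Springer sheaf.
Every eigenvalue of $\varphi(\Fr)$ on $\Ext^i(\LL(\pi),E\otimes\LL(\pi'))$ has absolute value $q^k$ for an integer $k\ge-i$.
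\end{Cor}

\begin{proof}
Work over one $\phi$, and let $E_a$ be the $a$-eigenspace of $\phi(\Fr)$ in $E$.
It is a representation of $H$ of exponent $k=\log_q|a|$.
The generalized $a$-eigenspace of $\varphi(\Fr)=\phi(\Fr)e^x$ is $\Ext^i(\LL(\pi),E_a\otimes\LL(\pi'))$.
All exponents in $\sS$ are integers, so this group vanishes unless $k\in\mathbb Z$.
In that case, tensoring with $E_a$ lowers the twisted degree by $k$.
By Theorem~\ref{thm:main}, both $\LL(\pi)$ and $E_a\otimes\LL(\pi')[-k]$ are then perverse, so the group vanishes for $i+k<0$.
\end{proof}

The bound is attained in Example~\ref{ex:PGL2}: take $\pi$ the Steinberg representation, $\pi'$ the trivial one, $E=\hat{\mathfrak g}$ and $i=-1$.

\end{document}
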